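# Condensate dynamics of the inclusion process on the lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dynamics of the condensed phase of the symmetric nearest-neighbour inclusion process with vanishing diffusivity on large tori. In dimension $d\ge2$ the macroscopic cluster masses converge to an explicit jump process that is reversible for the Poisson–Dirichlet law. It is not the Poisson–Dirichlet diffusion found on the complete graph. Mesoscopic clusters obey a nonlinear kinetic equation, and we obtain the exact coarsening law. In dimension one the mass profile converges to the sticky flow of Le Jan and Raimond.

## 1. Introduction and results

Put $V=L^d$ and $q=1/(2d)$. The inclusion process with diffusivity $\varepsilon$ on $(\mathbb Z/L\mathbb Z)^d$ has generator
$$
\mathcal Lf(\eta)=\sum_x\sum_{y\sim x}q\,\eta_x\Big(1+\frac{\eta_y}{\varepsilon}\Big)\big[f(\eta-\delta_x+\delta_y)-f(\eta)\big].\tag{1}
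$$
These are the usual rates $\eta_x(\varepsilon+\eta_y)$, with time normalised so that a lone particle jumps at rate one. The number of particles is $N$, and $|\cdot|$ is graph distance. Limits are taken as $L\to\infty$, with $\varepsilon=\varepsilon_L\to0$.

### Previous results

The equilibrium does not depend on the geometry. Cluster masses are Poisson–Dirichlet $\mathrm{PD}(\theta)$ if $\varepsilon V\to\theta$, and their size-biased law is exponential on scale $1/\varepsilon$ if $\varepsilon V\to\infty$ [15]. Chleboun, Gabriel and Grosskinsky [9] found the dynamics in both regimes on the complete graph: the Poisson–Dirichlet diffusion in the first, and a linear equation in the second. They note that lattices need other methods, because the masses are no longer Markovian and there are two time scales.

For spatial models the following was known.

* On a fixed finite graph, the formation and motion of condensates are described in [13, 4]. A single condensate on a growing torus is treated in [18].
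* For $d=1$, coarsening was studied heuristically in [6]. The distance between two particles converges to sticky Brownian motion [7, 1], which gives second moments of the density field.
* Kim and Landim [16] proved for $d=1$ and $N\asymp L$ that finitely many condensates converge to coalescing Brownian motions, provided $\varepsilon L^3\log L\to0$. In that regime condensates never split.

I know of no earlier limit theorem for interacting condensates on growing tori with $d\ge2$, nor for the full lattice dynamics in the regime $\varepsilon V\asymp1$ in any dimension.

### The collision rule

Let $d\ge2$, $\Omega=\{r\in\mathbb Z^d:|r|\ge2\}$ and $\Gamma=\{|r|=2\}$. For $r\in\Omega$ let $c(r)$ be the number of common neighbours of $0$ and $r$; it vanishes off $\Gamma$. Let $r_t$ be the walk on $\Omega$ that jumps to each neighbour in $\Omega$ at rate $2q$, and put
$$Y_t=q\int_0^tc(r_s)\,ds .$$
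We define a constant $\kappa$, a random variable $Y$ and a factor $\gamma=\gamma(M)$.

* For $d=2$, put $\kappa=2\pi$, $Y=\infty$ and $\gamma=\log M$.
* For $d\ge3$, let $\mathrm{es}(r)$ be the probability that simple random walk from $r\in\Gamma$ never returns to $\{|r|\le2\}$. Put $\kappa=2\sum_{r\in\Gamma}\mathrm{es}(r)$ and $\gamma=1$. Let $Y=Y_\infty$, where $r_0$ has law $2\,\mathrm{es}/\kappa$.

The time scale associated with a volume $M$ is $T(M)=\gamma M/\kappa$.

A **collision** of masses $z,z'>0$ is the following operation. Sample $Y$. Start two independent Feller diffusions, with generator $x\partial_x^2$, from $e^{-Y}z$ and $e^{-Y}z'$. Stop them when their sum reaches $z+z'$. If this happens and both are then positive, they are the new masses $(Z,Z')$. Otherwise the masses merge: $(Z,Z')=(z+z',0)$.

By scaling, the merging probability depends only on $u=z/(z+z')$. Call it $\omega(u)$. For $d=2$ every collision is a merger.

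### Results

Let $\overline\nabla=\{z_1\ge z_2\ge\dots\ge0,\ \sum z_i\le1\}$, with the product topology. Let $F$ be a polynomial in the sums $\sum_iz_i^n$, $n\ge2$. When $\sum z_i=1$, put
$$
\mathcal GF(z)=\sum_{i<j}\mathbb E\big[F(z^{ij})-F(z)\big]+\frac\theta2\sum_i\int_0^1\big[F(z^{i,u})-F(z)\big]\frac{\omega(u)\,du}{u(1-u)} .\tag{2}
$$
The sums run over positive masses. In $z^{ij}$ the masses $z_i,z_j$ have collided, and in $z^{i,u}$ the mass $z_i$ has split into $uz_i$ and $(1-u)z_i$. We shall see that $\mathcal GF$ extends continuously to $\overline\nabla$.

A *separation scale for $M$* is a sequence $\delta\to\infty$, with the additional requirement $\log\delta\sim\frac12\log M$ if $d=2$.

**Theorem 1 (macroscopic clusters).** Let $d\ge2$ and $\theta\in[0,\infty)$. The closure of $\mathcal G$ generates a Feller process $(Z_t)$ on $\overline\nabla$. Its unique stationary law is $\mathrm{PD}(\theta)$, and this law is reversible.

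Suppose that $\varepsilon V\to\theta$ and that $N\to\infty$ at any rate. Let $Z^L_t$ be the decreasing rearrangement of $\eta(tT(V))/N$. Assume that $Z_0^L\to Z_0$ in law and that, for some separation scale $\delta$ for $V$,
$$
\mathbb E\,\Theta(\eta(0))\to0,\qquad\text{where }\ \Theta(\eta)=N^{-2}\sum_{0<|x-y|<\delta}\eta_x\eta_y .\tag{3}
$$
Then $Z^L\to Z$ in finite-dimensional distributions.

Condition (3) excludes collisions at time $0+$. It holds, for example, for any configuration whose sites have been permuted uniformly at random. For $d=2$ the limit is a fragmentation–coalescence process in the sense of [3]: each pair of clusters merges at rate one, and each cluster splits at rate $\theta\,du/(2u(1-u))$.

For clusters on a scale $M\ll V$ we use, as in [9], the size-biased empirical measure
$$\nu^L_t=\frac1V\sum_x\eta_x\,\delta_{\eta_x/M},\qquad \eta=\eta(tT(M)).$$

**Theorem 2 (kinetic equation).** Let $d\ge2$, $M\to\infty$, $M/V\to0$, $\varepsilon M\le1$ and $\varepsilon M\to\theta\in[0,1]$. Let $\nu_0$ be a measure on $[0,\infty)$ with mass $\rho>0$ and a finite exponential moment. Assume that for all $m$ and all $n_1,\dots,n_m\ge1$, uniformly over distinct sites $x_i$,
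$$
\mathbb E\prod_{i=1}^mM^{1-n_i}\eta_{x_i}(0)^{n_i}\longrightarrow\prod_{i=1}^m\int z^{n_i-1}\nu_0(dz).\tag{4}
$$
Then for each $t$, the measure $\nu^L_t$ converges in probability, weakly and with all moments, to a deterministic measure $\nu_t$. This is the unique solution with finite moments, started from $\nu_0$, of
$$
\begin{aligned}
\frac d{dt}\int\frac{\varphi(z)}z\,\nu_t(dz)={}&\frac12\iint\frac{\mathbb E[\varphi(Z)+\varphi(Z')]-\varphi(z)-\varphi(z')}{zz'}\,\nu_t(dz)\,\nu_t(dz')\\
&+\frac\theta2\iint\frac{\varphi(uz)+\varphi((1-u)z)-\varphi(z)}z\,\frac{\omega(u)\,du}{u(1-u)}\,\nu_t(dz).
\end{aligned}\tag{5}
$$
Here $\varphi$ ranges over polynomials with $\varphi(0)=0$, for which the quotients by $z$ and $zz'$ are polynomials. If $\theta>0$, then $\nu_t/\rho$ converges as $t\to\infty$ to the exponential law of mean $\rho/\theta$.

The choice $M=1/\varepsilon$ covers the whole regime $\varepsilon V\to\infty$. Independent occupation numbers with a fixed law having mean $\rho$ and all moments satisfy (4) with $\nu_0=\rho\delta_0$.

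**Theorem 3 (coarsening law).** Let $d\ge2$, and start from i.i.d. occupation numbers with a fixed law having mean $\rho>0$ and all moments. Put
$$a(t)=\frac{\pi t}{\log t}\quad(d=2),\qquad a(t)=\frac t{G_d-1}\quad(d\ge3),$$
where $G_d$ is the expected number of visits to $0$, including time zero, of simple random walk on $\mathbb Z^d$. If $t=t_L\to\infty$ and $a(t)=o(\min(V,1/\varepsilon))$, then
$$\frac1N\sum_x\eta_x(t)\,\delta_{\eta_x(t)/(\rho a(t))}\longrightarrow ze^{-z}\,dz\qquad\text{weakly, in probability.}$$

**Theorem 4 (dimension one).** Let $d=1$, $\varepsilon L\to\theta\in[0,\infty)$ and $N\to\infty$. Consider the probability measures $\chi^L_t=N^{-1}\sum_x\eta_x(tL^2)\delta_{x/L}$ on $\mathbb T=\mathbb R/\mathbb Z$. If $\chi_0^L\to\chi_0$ in law, then $\chi^L$ converges in law, in the Skorokhod topology, to $(\chi_0\mathsf K_{0,t})_{t\ge0}$. Here $\mathsf K$ is independent of $\chi_0$. For $\theta>0$ it is the Brownian sticky flow of Le Jan and Raimond [21] with parameter $1/(1+\theta)$. For $\theta=0$ it is the coalescing Brownian flow.

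Thus the coalescing limit needs only $\varepsilon L\to0$, and this condition is sharp. Under their stronger assumption, Kim and Landim also follow labelled condensates pathwise, which we do not. We also do not treat $d=1$ with $\varepsilon L\to\infty$.

### Method and credit

Self-duality reduces all four theorems to a fixed number $k$ of particles. We diagonalise the encounter of two clusters exactly, and obtain the splitting rates from the merging rates by reversibility. A single estimate, Proposition 9, then gives Theorems 1–3.

The use of trace processes comes from metastability theory [2]. A slow–fast reduction for $k$ particles on a fixed graph appears in [17]. The time scales and the profile $ze^{-z}$ have counterparts for coalescing walks and the voter model [10, 5, 22], and collision rates of capacity type appear in [14]. Mosco convergence was used for two particles in [1].

Constants $c,C$ may depend on $d$, $k$, the time horizon and fixed test functions, but not on $L$.

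## 2. Duality and excursions

Write $(a)_n$ for falling and $a^{(n)}$ for rising factorials. For a $k$-particle configuration $\xi$, let $m(\xi)$ be the number of occupied sites. Its *type* $\pi(\xi)$ is the partition $(n_1,\dots,n_m)$ of $k$ formed by its nonzero occupation numbers. The process is reversible for the weights
$$\mu(\xi)=\prod_x\frac{\varepsilon^{(\xi_x)}}{\xi_x!}=\frac{\varepsilon^m}{n_1\cdots n_m}\,(1+O(\varepsilon)).\tag{6}$$
It is also self-dual [12]:
$$\mathbb E_\eta D(\xi,\eta(t))=\mathbb E_\xi D(\xi_t,\eta),\qquad D(\xi,\eta)=\prod_x\frac{(\eta_x)_{\xi_x}}{\varepsilon^{(\xi_x)}},\tag{7}$$
where $\xi_t$ is the $k$-particle process. Multiplying (7) by $\mu(\xi)$ and using reversibility gives the **sampling property**: $k$ particles drawn without replacement from $\eta(t)$ have the law of $\xi_t$, when $\xi_0$ is drawn in the same way from $\eta(0)$.

The kernel $p_s$ of the rate-one walk on the torus satisfies the standard bounds
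$$|p_s(x)-V^{-1}|\le Cs^{-d/2},\quad p_s(x)\le C|x|^{-d},\quad\|\nabla p_s\|_1\le Cs^{-1/2},\quad\|\partial_sp_s\|_1\le C/s.\tag{8}$$
A configuration is *$\delta$-separated* if distinct occupied sites are at distance at least $\delta$.

**Lemma 5.** From any initial configuration,
$$\mathbb P(\xi_t\text{ is not }\delta\text{-separated})\le C\delta^d\,(t^{-d/2}+V^{-1}+\varepsilon).$$

*Proof.* By sampling, it suffices to take $k=2$. The difference of the positions is a rate-two walk with extra jumps into $0$. It is reversible for the measure with mass $1+1/\varepsilon$ at $0$ and mass $1$ elsewhere. Started from $0$, it is therefore at a given $r\ne0$ with probability at most $\varepsilon$, at every time. Paths that avoid $0$ contribute at most $\max p_{2t}$. Sum over $0<|r|<\delta$. ∎

Split the jumps in (1) into *slow* jumps, of rate $q\xi_x$, and *fast* jumps, of rate $q\xi_x\xi_y/\varepsilon$. Slow jumps have total rate $k$. Fast jumps never fill an empty site.

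Let $S$ be the set of *stable* configurations, those with no two adjacent occupied sites. Their occupied sites are called clusters. An *excursion* from $\xi\in S$ begins with the first jump and ends at the first subsequent time in $S$, possibly at once.

**Lemma 6.** From any unstable configuration, the mean time until the process reaches $S$ or makes a slow jump is at most $C\varepsilon$. The slow jump comes first with probability at most $C\varepsilon$. Moreover:

1. An excursion has more than $j$ slow jumps with probability at most $(C\varepsilon)^j$.
2. The mean time it spends having made exactly $j$ slow jumps is at most $(C\varepsilon)^j$.
3. If it has $j+1$ slow jumps, it increases $m$ by at most $j$.

*Proof.* Off $S$, fast jumps have total rate at least $2q/\varepsilon$, and all positive fast rates are comparable. Some sequence of at most $k^2$ fast jumps leads to $S$. This gives the first two assertions, and the Markov property gives 1 and 2.

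If $m$ increased by $j+1$, no site would ever have been emptied. The two adjacent sites involved in the first jump would then both be occupied at the end, which is impossible. ∎

For $\xi\in S$ define
$$Qh(\xi)=k\,\mathbb E_\xi[h(\text{endpoint of the excursion})-h(\xi)],\qquad Jh(\xi)=k\,\mathbb E_\xi\int_{\text{excursion}}h(\xi_s)\,ds .$$
Then $Q$ generates the trace of the process on $S$, so it is reversible for $\mu$. Dynkin's formula gives
$$Qh=\mathcal Lh+J\mathcal Lh\quad\text{on }S.\tag{9}$$

Define $Q_0$ like $Q$, but with all slow jumps after the first suppressed. It does not depend on $\varepsilon$, and each row of $Q-Q_0$ has absolute sum $O(\varepsilon)$. Let $X_t$ be the chain generated by $Q_0$. By Lemma 6, $m(X_t)$ never increases.

A cluster of size $a$ emits a particle to a given neighbour $y$ at rate $qa$. If $y$ is adjacent to no other cluster, the fast dynamics is a fair gambler's ruin, and the whole cluster ends at $y$ with probability $1/a$. Hence
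$$Q_0=Q_{\rm free}+Q_{\rm hit}.$$
Under $Q_{\rm free}$, each cluster jumps to each neighbouring site at rate $q$, provided the result is stable. The part $Q_{\rm hit}$ comes from emissions to a common neighbour of several clusters. It vanishes unless two clusters are at distance $2$.

## 3. Two clusters

In Sections 3–5, $d\ge2$. Consider two clusters on $\mathbb Z^d$, of sizes $a$ and $b=n-a$.

Let $g$ be a function on $\{1,\dots,n-1\}$. Run the fast dynamics on a path of three sites, with $a'$ and $b'$ particles at the ends and $n-a'-b'$ in the middle. Let $h(a',b')$ be the expected final value of $g(\text{size of the first cluster})$, where outcomes with a single cluster count as $0$. Put
$$A_ng(a)=a\,h(a-1,b)+b\,h(a,b-1)-n\,g(a).$$
This is a sub-Markov generator in which killing means merging. All its killing rates are positive.

Under $Q_0$ and before merging, the relative position is the walk $r_t$, and the sizes evolve by $qc(r_t)A_n$. Therefore
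$$\mathbb E_{r,a}[g(a_t);\text{ not merged}]=\mathbb E_r\big[e^{Y_tA_n}\big]g(a).\tag{10}$$
Letting $\varepsilon\to0$ in detailed balance for $Q$, and using (6), shows that $A_n$ is self-adjoint for
$$\langle f,g\rangle_n=\sum_{a=1}^{n-1}\frac n{ab}f(a)g(a).$$

We now diagonalise $A_n$. Put $e_i(a)=(a)_i/(i!\,(i-1)!)$ for $i\ge1$, put $e_0=0$, and set
$$H_j(a,b)=\sum_{i=1}^{j-1}(-1)^ie_i(a)\,e_{j-i}(b),\qquad 2\le j\le n .$$
The fast generator on the path is $q\varepsilon^{-1}(n-a-b)(\mathsf D_a+\mathsf D_b)$, where $\mathsf Df(a)=a[f(a+1)+f(a-1)-2f(a)]$. Since $\mathsf De_i=e_{i-1}$, the sum $(\mathsf D_a+\mathsf D_b)H_j$ telescopes to zero. Also $H_j$ vanishes when $ab=0$. So for $g(a)=H_j(a,n-a)$ we have $h=H_j$. The identity $a[e_i(a-1)-e_i(a)]=-ie_i(a)$ now gives
$$A_nH_j=-jH_j .\tag{11}$$
As $H_j(1,n-1)\ne0$, these $n-1$ functions form an eigenbasis.

Define the sub-Markov matrix $K_n=\mathbb E\,e^{YA_n}$, which is zero for $d=2$. Put $\omega_n=(I-K_n)1>0$.

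**Lemma 7.** Let $M,\tau\to\infty$, with $\log\tau\sim\log M$ if $d=2$. Then
$$\gamma\sum_{r\in\Gamma}qc(r)\,\mathbb E_r\big[A_ne^{Y_\tau A_n}\big]\longrightarrow\kappa(K_n-I).$$
Two clusters started at distance $2$ are unmerged at time $\tau$ with probability $O(1/\gamma)$.

*Proof.* Put $\lambda_j(t)=jq\sum_rc(r)\mathbb E_re^{-jY_t}$, a decreasing function of $t$. By (10) and (11), both claims follow from
$$\gamma\lambda_j(\tau)\to\kappa\,(1-\mathbb Ee^{-jY}).\tag{12}$$

Let $d\ge3$. Let $\mathsf G$ be the Green operator of $r_t$, and $h(r)=\mathbb E_re^{-jY_\infty}$. The Markov property gives $1-h=\mathsf G(jqch)$. The last-exit decomposition gives $\mathsf G(2\,\mathrm{es})=1$ on $\Gamma$. Since $\mathsf G$ is symmetric, $\sum jqch=\sum2\,\mathrm{es}\,(1-h)$. This is (12).

Let $d=2$. Kill $r_t$ at rate $jqc(r_t)$, and let $\zeta$ be its lifetime. The killed kernel is symmetric, so
$$\int_0^\infty e^{-st}\lambda_j(t)\,dt=\sum_{r\in\Omega}\mathbb E_re^{-s\zeta}.$$
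By recurrence, $\zeta<\infty$ almost surely from each of the finitely many points of $\Gamma$. By the strong Markov property, replacing $\zeta$ by the hitting time of $\Gamma$ therefore changes the sum by a factor $1+o(1)$ as $s\downarrow0$. The same holds for the hitting time of $0$ by the unrestricted rate-two walk, which agrees with $r_t$ until it hits $\Gamma$. For that hitting time, the sum over $\mathbb Z^2$ equals
$$\Big(s\int_0^\infty e^{-st}p^{\mathbb Z^2}_{2t}(0)\,dt\Big)^{-1}\sim\frac{2\pi}{s\log(1/s)}.$$
Karamata's theorem for monotone densities gives $\lambda_j(t)\sim2\pi/\log t$. ∎

We next relate $K_n$ to the collision rule. Let $K(u,dv)$ be the sub-Markov kernel on $(0,1)$ that gives the new mass fraction in a collision without merger, so that $\omega=1-K1$. Write
$$\beta_a(u)=\binom nau^a(1-u)^b,\qquad\bar g=\sum_{a=1}^{n-1}g(a)\beta_a .$$

**Lemma 8.** We have $K\bar g=\overline{K_ng}$, and
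$$\int_0^1\beta_a(u)\frac{\omega(u)\,du}{u(1-u)}=\frac n{ab}\,\omega_n(a).$$

*Proof.* Let $\tilde H_j$ be $H_j$ with falling factorials replaced by powers. It is homogeneous of degree $j$, vanishes on the axes, and is annihilated by $z\partial_z^2+z'\partial_{z'}^2$. If the sum of the two Feller diffusions never reaches its target, it is absorbed at $0$. Optional stopping therefore shows that $h_j(u)=\tilde H_j(u,1-u)$ satisfies $Kh_j=\mathbb E[e^{-jY}]\,h_j$. Since $\overline{H_j}=(n)_jh_j$, the first claim follows from (11).

In the variables $s=z+z'$ and $u$, the operator above is $s\partial_s^2+s^{-1}u(1-u)\partial_u^2$. Thus $u(1-u)h_j''=-j(j-1)h_j$. So the $h_j$ are orthogonal for $du/(u(1-u))$, and they span the polynomials vanishing at $0$ and $1$. Testing against products of such polynomials shows that the measure $K(u,dv)\,du/(u(1-u))$ is symmetric.

Finally $\int\beta_a\,du/(u(1-u))=n/(ab)$. Using the symmetry of both kernels,
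$$\int\frac{\beta_a\,K1}{u(1-u)}\,du=\int\frac{K\beta_a}{u(1-u)}\,du=\sum_{a'}\frac n{a'(n-a')}K_n(a',a)=\frac n{ab}K_n1(a).$$
This gives the second claim. ∎

Define two Markov generators on partitions of $k$.

* Under $\mathcal C$, each pair of parts $a,b$, with $n=a+b$, is chosen at rate one. It becomes $a',n-a'$ with probability $K_n(a,a')$, and a single part $n$ with probability $\omega_n(a)$.
* Under $\mathcal F$, each part $n$ splits into $a$ and $b=n-a$ at rate $\frac n{2ab}\omega_n(a)$, for $a=1,\dots,n-1$.

## 4. The main estimate

Let $M\to\infty$ and $w=w_L$ satisfy
$$M\le V,\qquad w\ge1,\qquad\varepsilon wM\le C.$$
Write $T=T(M)$ and $\|h\|=\sup_\xi w^{-m(\xi)}|h(\xi)|$. The weight $w$ lets us compute asymptotically the small splitting probabilities needed for Theorem 3.

**Proposition 9.** Fix $k$, $t_0$ and a function $f$ on partitions of $k$. Let $U_0$ be functions on $k$-particle configurations with $\|U_0-w^mf\circ\pi\|\to0$. Put
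$$U(t,\xi)=\mathbb E_\xi U_0(\xi_t),\qquad\hat U(t)=\exp\Big\{\frac{t\kappa}\gamma\big(V^{-1}\mathcal C+\varepsilon\mathcal F\big)\Big\}(w^mf).$$
Then $\sup_{t\le t_0T}\|U(t)\|$ is bounded. For every separation scale $\delta$ for $M$,
$$w^{-m(\xi)}\,|U(t,\xi)-\hat U(t,\pi(\xi))|\to0$$
uniformly over $t\le t_0T$ and $\delta$-separated $\xi$.

*Proof.* Put $\ell=\log M$, $\Lambda=M^{1/d}$, and
$$s_0=\Lambda^2\ell^{-2},\qquad R=\Lambda\ell^{-2},\qquad\sigma=\Lambda^2\ell^{-6},\qquad\tau=\Lambda^2\ell^{-10}.$$
By decreasing $\delta$ we may assume $\delta\le\Lambda\ell^{-6}$. All times below lie in $[0,t_0T]$.

The generator defining $\hat U$ has operator norm $O(1/T)$ in the weighted norm. Hence $\|\hat U\|\le C$ and $\|\partial_t\hat U\|\le C/T$. Define
$$B=1+\sup_t\|U(t)\|,\qquad e(t)=\sup_{s\le t}\ \sup_{\xi\ \delta\text{-separated}}w^{-m(\xi)}|U(s,\xi)-\hat U(s,\pi(\xi))| .$$
We prove only at the end that $B$ is bounded. Until then, $o(B)$ means $B$ times a quantity tending to zero uniformly. We write $\mathrm{Err}(t)$ for any quantity bounded in absolute value by $\gamma^{-1}(Ce(t)+o(B))$. In particular $B\ell^{-2}=\mathrm{Err}(t)$.

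**Step 1: reduction to $X$.** By Lemma 6, both $J$ and $Q-Q_0$ have norm at most $C\sum_{j\ge1}(C\varepsilon w)^j\le C/M$. Put $W=U+JU$ on $S$. By (9),
$$\partial_tW=QU,\qquad\|W-U\|\le CB/M.\tag{13}$$
Hence $\|\partial_tW-Q_0W\|\le CB/M$. Apply Dynkin's formula to $W(t-s,X_s)$, recalling that $m(X_s)$ does not increase. For $\xi\in S$ and any stopping time $\zeta\le t$, we get
$$U(t,\xi)=\mathbb E_\xi U(t-\zeta,X_\zeta)+w^{m(\xi)}\,O\big(B(1+\mathbb E\zeta)/M\big).\tag{14}$$

This derivation did not use the form of $U_0$. Apply it with $w=1$ to the indicator of not being $\delta$-separated, and use Lemma 5. Uniformly over $\xi\in S$,
$$\mathbb P_\xi(X_s\text{ is not }\delta\text{-separated})\to0\qquad\text{for }s\in\{\tau/2,\tau\}.\tag{15}$$

**Step 2: regularity.** Let $t\ge\sigma$ and $t'\in[t-\tau,t]$. Let $\xi,\xi'$ be $R/4$-separated, with $\xi'$ obtained by moving the $m$ clusters of $\xi$ a total distance $h$. Then
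$$|U(t,\xi)-U(t',\xi')|\le CBw^m\big(\ell^{-2}+h/\sqrt\sigma\big).\tag{16}$$
Indeed, by (14) both values are averages of $U(t-\sigma,\cdot)$, up to an error $O(Bw^m\ell^{-6})$. Outside an event of probability $O(\sigma/R^2)=O(\ell^{-2})$, the clusters move as independent walks. By (8), the two laws of independent walks differ in total variation by $O(h/\sqrt\sigma+\tau/\sigma)$.

**Step 3: two clusters in contact.** Let $t\ge\sigma$. Suppose $\xi$ has $m$ clusters, two of which have sizes $a$ and $b=n-a$ and relative position $r\in\Gamma$. Suppose all other distances between clusters are at least $R/2$.

Let $\xi^*$ be obtained by replacing the pair with one cluster within distance $2$ of it. Let $\pi_{a'}$ be the type obtained by giving the pair sizes $a',n-a'$, and put $g(a')=\hat U(t,\pi_{a'})-\hat U(t,\pi(\xi^*))$. We claim that
$$U(t,\xi)-U(t,\xi^*)=\mathbb E_r\big[e^{Y_\tau A_n}\big]g(a)+w^m\,\mathrm{Err}(t).\tag{17}$$

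Apply (14), with $\zeta$ the first of three times: $\tau$, the merger of the pair, and the first time some cluster has moved a distance $R/10$. Until $\zeta$ the pair evolves as in Section 3, and the other clusters are free.

Each cluster position is a martingale with bounded jumps and rates, plus a bounded drift acting only while the pair is at distance $2$. The mean time spent at distance $2$ before merging is bounded, because the killing rates of $A_n$ are positive. So the maximal displacement has mean $O(\sqrt\tau)$. The third way of stopping thus has probability $O(\sqrt\tau/R)=O(\ell^{-3})$.

If the pair merges, (16) lets us replace $U(t-\zeta,X_\zeta)$ by $U(t,\xi^*)$. The mean error is $O(Bw^m\ell^{-2})$, since $\sqrt{\tau/\sigma}=\ell^{-2}$.

By Lemma 7, $\mathbb P(\zeta>\tau/2)=O(1/\gamma)$. By the Markov property at $\tau/2$ and (15), the event that $\zeta=\tau$ and $X_\tau$ is not $\delta$-separated has probability $o(1/\gamma)$. On the rest of $\{\zeta=\tau\}$,
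$$U(t-\tau,X_\tau)-U(t,\xi^*)=g(a_\tau)+w^m\,O(e(t)+\tau/T).$$
Together with (10), these estimates prove (17).

**Step 4: collisions.** Let $t$ and $\xi$ be as in Step 3. A transition of $Q_{\rm hit}$ either changes the sizes of the pair in place or merges it. Use (17) for the former and (16) for the latter:
$$Q_{\rm hit}U(t,\xi)=qc(r)\,\mathbb E_r\big[A_ne^{Y_\tau A_n}\big]g(a)+w^m\,\mathrm{Err}(t).\tag{18}$$
This is $O(Bw^m/\gamma)$. By Lemma 7, the main term summed over $r\in\Gamma$ is
$$\frac\kappa\gamma(K_n-I)g(a)+o(w^m/\gamma).$$
The quantity $(K_n-I)g(a)$ is exactly the contribution of this pair to $\mathcal C\hat U(t,\pi(\xi))$.

**Step 5: splitting.** Let $t\ge\sigma$, and let $\xi$ be $R$-separated with $m$ clusters. We claim that
$$(Q-Q_0)U(t,\xi)=\frac{\varepsilon\kappa}\gamma\,\mathcal F\hat U(t,\pi(\xi))+\frac{w^m}M\,\mathrm{Err}(t).\tag{19}$$

An excursion with at most two slow jumps has one of two kinds of endpoint. Either clusters have moved a bounded distance and the type is unchanged, or one cluster has been replaced by two at distance $2$, both within distance $2$ of the original.

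By (16), endpoints of the first kind contribute $O(\varepsilon Bw^m\ell^{-2})$ to the left side of (19). By Lemma 6, endpoints of neither kind contribute $O(Bw^m(\varepsilon w)^2)$. Both fit in the error term.

Let $\xi'$ be of the second kind, with a cluster of size $n$ split into $a$ and $b$. Then $Q_0(\xi,\xi')=0$. Reversibility and (6) give
$$Q(\xi,\xi')=\frac{\mu(\xi')}{\mu(\xi)}\,Q(\xi',\xi)=\varepsilon\,\frac n{ab}\,Q_0(\xi',\xi)+O(\varepsilon^2).$$
Fix $a$ and the relative position $r$, and sum over translates of the pair. The sum of $Q_0(\xi',\xi)$ is then the total merging rate $-qc(r)A_n1(a)$. The labels $(r,a)$ and $(-r,b)$ describe the same configurations, which gives a factor $\frac12$.

Apply (17) to $\xi'$, with $\xi^*=\xi$. Up to an error $\varepsilon w^{m+1}\mathrm{Err}(t)$, the cluster contributes
$$\frac\varepsilon2\sum_{r\in\Gamma}qc(r)\,\big\langle-A_n1,\ \mathbb E_r[e^{Y_\tau A_n}]g\big\rangle_n=\frac{\varepsilon\kappa}{2\gamma}\langle\omega_n,g\rangle_n+o(\varepsilon w^{m+1}/\gamma).$$
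The equality uses self-adjointness and Lemma 7. Since $\varepsilon w\le C/M$, summing over clusters proves (19).

**Step 6: averaging over positions.** Fix a $\delta$-separated configuration $\xi=\sum_{i=1}^mn_i\delta_{x_i^0}$ of type $\pi$. Let $\Phi_s(x)=\prod_ip_s(x_i-x_i^0)$ be the law of $m$ independent walks, and let $\Delta$ be their generator. Write
$$\langle\Phi,h\rangle=\sum_x\Phi(x)\,h\Big(\sum_in_i\delta_{x_i}\Big),$$
where the sum is over $x$ with all mutual distances at least $2$.

With probability $1-o(1)$, no two of these walks come within distance $2$ before time $s_0$. Indeed, by (8), the mean time a given pair spends within distance $2$ up to time $2s_0$ is at most
$$C\int_0^{2s_0}\min(\delta^{-d},s^{-d/2})\,ds=o(\gamma).$$
Given that the pair gets there before $s_0$, this mean is at least $c\gamma$.

Since $s_0=o(M)$, (14) now shows that $e(s_0)=o(B)$. For $t>s_0$ put $F(s)=\langle\Phi_s,W(t-s)\rangle$. Then (13) and (14) give
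$$F(s_0)=U(t,\xi)+w^mo(B),\qquad F(t)=\hat U(0,\pi)+w^mo(B).$$
The operator $Q_{\rm free}$ is symmetric in the positions, so by (13)
$$F'(s)=\langle\Delta\Phi_s,W-U\rangle+\langle(\Delta-Q_{\rm free})\Phi_s,U\rangle-\langle\Phi_s,(Q-Q_{\rm free})U\rangle,\tag{20}$$
with $U$ and $W$ evaluated at time $t-s$. For $s\ge s_0$ we have $\|p_s\|_\infty\le C\ell^d/M$.

The first term of (20) is $O(Bw^m/(sM))$. In the second, $(\Delta-Q_{\rm free})\Phi_s$ is a sum of gradients of $\Phi_s$ at points where two walks are at distance $2$. That term is therefore at most
$$CBw^m\|\nabla p_s\|_1\|p_s\|_\infty\le CBw^ms_0^{-1/2}\ell^d/M.$$
Both terms have integral $w^mo(B)$ over $[s_0,t]$. The third term is always $O(Bw^m\ell^d/M)$, so the times with $t-s<\sigma$ also contribute $w^mo(B)$.

Now let $t-s\ge\sigma$. By (8) and independence, $\Phi_s$ has three properties.

* The configuration fails to be $R$-separated with probability $O(R^d\|p_s\|_\infty)=O(\ell^{-2})$.
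* A given pair has a given relative position $r\in\Gamma$ with probability $V^{-1}+O(s^{-d/2})$.
* Given that event, some other distance is less than $R$ with probability $O(\ell^{-2})$.

Write $Q-Q_{\rm free}=Q_{\rm hit}+(Q-Q_0)$. Use Steps 4 and 5 on the configurations to which they apply. On the others use $\|Q_{\rm hit}U\|\le CB$ and $\|(Q-Q_0)U\|\le CB/M$. This gives
$$\langle\Phi_s,(Q-Q_{\rm free})U(t-s)\rangle=(\partial_t\hat U)(t-s,\pi)+\frac{w^m}M\mathrm{Err}(t-s)+O\Big(\frac{Bw^m}{\gamma\,s^{d/2}}\Big).$$
The integral $\gamma^{-1}\int_{s_0}^{t_0T}s^{-d/2}ds$ tends to zero; for $d=2$ it is $O(\log\ell/\ell)$. Integrating (20) therefore yields
$$e(t)\le o(B)+\frac CT\int_0^te(s)\,ds .$$
By Gronwall's lemma, $e(t_0T)=o(B)$.

**Step 7: $B$ is bounded.** Let $\xi\in S$, and apply (14) with $\zeta=\min(t,\tau)$. If $t\le\tau$, use $\|U_0\|\le C$. If $t>\tau$, use (15), $\|\hat U\|\le C$ and $e=o(B)$. In both cases
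$$|U(t,\xi)|\le w^{m(\xi)}(C+o(B)).$$
For unstable $\xi$, run the process until time $t$, until it reaches $S$, or until its first slow jump, whichever comes first. The last case has probability $O(\varepsilon)$ and increases $m$ by at most one. The other cases do not increase $m$. Since $\varepsilon w\to0$, the same bound holds.

Hence $B\le C+o(B)$. So $B$ is bounded and $e(t_0T)\to0$. ∎

## 5. Proofs of Theorems 1–3

### Proof of Theorem 1

For $z\in\overline\nabla$, draw $k$ independent points. Each falls in cluster $i$ with probability $z_i$, and otherwise forms a singleton. Let $\hat f(z)$ be the expectation of $f$ of the resulting partition of $k$. As $k$ and $f$ vary, the $\hat f$ form the algebra of polynomials in the sums $\sum_iz_i^n$, $n\ge2$. This algebra is dense in $C(\overline\nabla)$; see [19].

We first show that, when $\sum z_i=1$,
$$\mathcal G\hat f=\big((\mathcal C+\theta\mathcal F)f\big)^{\wedge}.\tag{21}$$
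Fix $i<j$. Condition on the number $n$ of points in clusters $i$ and $j$ together, and on all the other points. The conditional expectation of $f$ is a constant plus $\bar g(u)$. Here $u=z_i/(z_i+z_j)$, and $g(a)$ is the value of $f$ with parts $a,n-a$ minus its value with one part $n$. By Lemma 8, a collision changes this on average by $\overline{(K_n-I)g}(u)$.

Similarly, condition on $n$ points in cluster $i$. Splitting that cluster at $u$ changes the expectation by $\bar g(u)$, and Lemma 8 evaluates the integral over $u$. The terms are $O(z_iz_j)$ and $O(z_i^2)$ respectively, so they may be summed. This proves (21), whose right side is the continuous extension of $\mathcal G\hat f$.

Put $P_t\hat f=(e^{t(\mathcal C+\theta\mathcal F)}f)^\wedge$. We may assume $\delta\le L(\log V)^{-6}$. Use the sampling property and Proposition 9, with $M=V$ and $w=1$. Sampling with and without replacement differ by $O(1/N)$. Hence, uniformly in $\eta$,
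$$\big|\mathbb E_\eta\hat f(Z_t^L)-P_t\hat f(Z_0^L)\big|\le o(1)+C\,\Theta(\eta).\tag{22}$$

Points with finitely many masses summing to one are dense in $\overline\nabla$, and they are limits of $\delta$-separated configurations. So (22) shows that $P_t$ is well defined on the algebra, is positive, and fixes constants. It therefore extends to a Feller semigroup. The algebra is dense and invariant, so it is a core, and by (21) the generator is the closure of $\mathcal G$.

By sampling and Lemma 5, $\mathbb E\,\Theta(\eta(tT))\to0$ for every $t>0$. For $t=0$ this is (3). Iterating (22) with the Markov property gives convergence of finite-dimensional distributions.

In equilibrium, (3) holds by Lemma 5, and the $k$-sample has law proportional to $\mu$. By (6), its type converges to the Ewens law, so $Z_0^L$ converges in law to $\mathrm{PD}(\theta)$. Reversibility passes to the limit. Finally, under $\mathcal C+\theta\mathcal F$ the one-part partition is accessible from every state. Each of these finite chains thus has a unique stationary law, and so does $Z$. ∎

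### Proof of Theorem 2

Put $\alpha_n=\int z^{n-1}d\nu$ and $v_n=\alpha_n/(n-1)!$. For $\varphi=z^n$, Lemma 8 gives
$$\mathbb E[Z^n+Z'^n]-z^n-z'^n=\sum_{a=1}^{n-1}\binom na\omega_n(a)\,z^az'^{\,b}.$$
It also evaluates the splitting term. So (5) is equivalent to
$$\dot v_n=\sum_{a=1}^{n-1}\frac n{2ab}\,\omega_n(a)\,\big(v_av_b-\theta v_n\big),\qquad v_1=\rho .\tag{23}$$

This system is triangular, so it has a unique solution, which is nonnegative. We have $v_n(0)\le C^n$ and $n/(2ab)\le1$. By induction, $v_n(t)\le C^ne^{(n-1)t}$. Hence at most one measure has the moments $\alpha_n(t)$. If $\theta>0$, induction also gives $v_n(t)\to\theta(\rho/\theta)^n$ as $t\to\infty$, which corresponds to the stated exponential law.

Apply Proposition 9 with $w=1/(\varepsilon M)$ and $U_0(\xi)=M^{-k}\,\mathbb ED(\xi,\eta(0))$. For $\xi=\sum n_i\delta_{x_i}$, duality gives
$$w^{-m}U(t,\xi)=(1+O(\varepsilon))\ \mathbb E\prod_i\frac{M^{1-n_i}\,(\eta_{x_i}(t))_{n_i}}{(n_i-1)!}.$$
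Powers and falling factorials differ by terms of lower degree, which carry extra factors $1/M$. So (4) gives the hypothesis of the proposition with $f(\pi)=\prod_iv_{n_i}(0)$.

Consider the equation satisfied by $u(t)=w^{-m}\hat U(tT)$. Its collision part is $O(M/V)$ and vanishes in the limit. Each split $\pi\to\pi'$ contributes its rate under $\mathcal F$ times $u(\pi')-\varepsilon M\,u(\pi)$. By (23), the limiting linear system is solved by $\prod_iv_{n_i}(t)$. Proposition 9 therefore gives
$$\mathbb E\prod_iM^{1-n_i}\eta_{x_i}(tT)^{n_i}\longrightarrow\prod_i\alpha_{n_i}(t)$$
uniformly over $\delta$-separated sites, where $\delta=\Lambda\ell^{-6}$. It also shows that the left side is bounded over all distinct sites.

Now $\int z^{n-1}d\nu^L_t=V^{-1}\sum_xM^{1-n}\eta_x(tT)^n$, and its mean tends to $\alpha_n(t)$. In its second moment, the diagonal contributes $O(M/V)$, and other pairs closer than $\delta$ contribute $O(\delta^d/V)$. The remaining pairs give $\alpha_n(t)^2+o(1)$. So all moments converge in probability, and the method of moments completes the proof. ∎

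### Proof of Theorem 3

Choose $M$ with $T(M)=t$. Then $M\asymp a(t)$, so Theorem 2 applies with $\theta=0$ and $\nu_0=\rho\delta_0$.

Put $\vartheta=1-\mathbb Ee^{-2Y}$. By (11), the function $ab=-H_2$ satisfies $(I-K_n)(ab)=\vartheta\,ab$. By self-adjointness,
$$\sum_a\omega_n(a)=\tfrac1n\langle ab,(I-K_n)1\rangle_n=(n-1)\vartheta .$$
It follows that $v_n(s)=n\rho^n(\vartheta s/2)^{n-1}$ solves (23). Hence $\nu_1/\rho$ is the Gamma law with shape $2$ and scale $\rho\vartheta/2$. Since $N/V\to\rho$ in probability, it remains to check that $\vartheta M/2\sim a(t)$.

For $d=2$ we have $\vartheta=1$ and $M\sim2\pi t/\log t$.

For $d\ge3$, (12) gives $\vartheta M=\vartheta\kappa t=\lambda_2(\infty)\,t$. The walk $r_t$ killed at rate $2qc$ is the rate-two simple walk killed on entering $\{|r|\le1\}$. So $\lambda_2(\infty)$ is twice the capacity of this ball, that is, twice the sum of its escape probabilities. The equilibrium potential of the ball is $1$ at the origin, and the Green function at a neighbour of the origin is $G_d-1$. The capacity is therefore $1/(G_d-1)$. ∎

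## 6. Proof of Theorem 4

Let $\Sigma_k$ be the space of unordered $k$-tuples in $\mathbb T$. We regard lattice configurations as points of $\Sigma_k$ by dividing positions by $L$. Let $P^L_t$ be the $k$-particle semigroup at time $tL^2$, and let $P_t$ be the $k$-point semigroup of the limiting flow on symmetric functions.

For $\theta=0$, $P_t$ is the Feller semigroup of coalescing Brownian motions. For $\theta>0$, (6) shows that $\mu$ converges weakly to the measure $\mathfrak m$ that has density $\theta^m/(n_1\cdots n_m)$ in the cluster positions on configurations of type $(n_1,\dots,n_m)$. Le Jan and Raimond [21] construct $P_t$ from the closure in $L^2(\mathfrak m)$ of
$$\mathcal E(f)=\frac12\int\sum_{i=1}^m(\partial_if)^2\,d\mathfrak m,\qquad f\in C^1(\mathbb T^k)\text{ symmetric},$$
where $\partial_i$ moves the $i$-th cluster. They prove that it is Feller.

In both cases $\chi_t=\chi_0\mathsf K_{0,t}$ is the Feller process characterised by $\mathbb E\chi_t^{\otimes k}(f)=\mathbb E\chi_0^{\otimes k}(P_tf)$. By sampling and [11, Theorem 4.2.11], it suffices to prove that
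$$\max_\xi|P^L_tf(\xi)-P_tf(\xi)|\to0\qquad\text{for }f\in C(\Sigma_k),\ t>0.\tag{24}$$

**Small displacements.** For smooth $\psi$, put $\xi(\psi)=\sum_x\xi_x\psi(x/L)$. Fast jumps cancel in its drift, which is therefore $O(L^{-2})$. Its quadratic variation grows at rate at most $CL^{-2}(1+\varepsilon^{-1}\mathbf 1_{\xi\notin S})$. By Lemma 6, the mean time spent off $S$ up to time $t$ is at most $C\varepsilon(1+t)$. So, uniformly in the initial state and for $s\le1$,
$$\mathbb E\sup_{u\le sL^2}|\xi_u(\psi)-\xi_0(\psi)|^2\le C(s+L^{-2}).\tag{25}$$
Finitely many functions $\xi\mapsto\xi(\psi)$ separate the points of $\Sigma_k$. By Aldous' criterion the rescaled processes are tight. Their jumps have size $1/L$, so all limits are continuous.

### The case $\theta=0$

Suppose that $\xi^L\to x\in\Sigma_k$ and $t_L\to t$. We show that $P^L_{t_L}f(\xi^L)\to P_tf(x)$, which implies (24) by compactness. For $t=0$ this follows from (25). For $t>0$ we use induction on the number $m$ of distinct points of $x$.

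Let $m=1$. A one-particle sample is a simple random walk. The difference in a two-particle sample hits $0$ in time $o(L^2)$ with high probability. By the proof of Lemma 5, it is nonzero at a given later time with probability at most $\varepsilon L\to0$. So with high probability all particles share one site at time $t_LL^2$, and its law is asymptotically Brownian. By the Markov property and tightness, the whole process converges to a single Brownian motion.

Let $m\ge2$. The $m$ groups of particles evolve as independent inclusion processes until two groups occupy adjacent sites. These independent processes converge to $m$ independent Brownian motions. Brownian paths cross immediately after they meet, and the groups cannot cross without becoming adjacent. So the first adjacency time and the state at that time converge jointly to the first meeting time and state. The strong Markov property and the induction hypothesis finish the proof.

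### The case $\theta>0$

Put $\mathcal E_L(f)=-L^2\langle f,\mathcal Lf\rangle_\mu$. To compare $L^2(\mu)$ with $L^2(\mathfrak m)$, we identify a lattice function, on each type, with a step function of the cluster positions.

**Comparison with a product form.** Let $\xi^{x\Rightarrow y}$ be $\xi$ with all particles at $x$ moved to $y$, and put
$$\mathcal D_L(f)=L^2\sum_\xi\mu(\xi)\sum_x\sum_{y\sim x}\big(f(\xi^{x\Rightarrow y})-f(\xi)\big)^2 .$$
Suppose $\xi_x>0$ and $\xi$ has $m'$ occupied sites outside $\{x,y\}$. Then $\mu(\xi)\le C\varepsilon^{m'+1}$. Move the particles one at a time. Each of these jumps has conductance (weight times rate) at least $c\varepsilon^{m'+1}$, and each jump is used by boundedly many such paths. Hence $\mathcal D_L\le C\mathcal E_L$.

Every configuration stays a fixed distance away from at least one of $k+1$ equally spaced points of $\mathbb T$. Take a Lipschitz partition of unity on $\Sigma_k$ such that each member $\phi$ is supported on configurations avoiding a neighbourhood of one of these points. Cut the circle at the lattice site nearest that point. As coordinates, use the position $y_1$ of the first particle and the successive gaps $y_2,\dots,y_k$.

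In these coordinates, $\mu$ is comparable to $\mathfrak n_L^{\otimes k}$, where $\mathfrak n_L$ gives mass $1$ to $0$ and mass $1/L$ to each of $1/L,2/L,\dots,1$. Let $\mathcal H_L$ be the form of $k$ independent copies of the chain on $L^2(\mathfrak n_L)$ with form $L\sum_y(F(y+1/L)-F(y))^2$.

To decrease $y_i$ by $1/L$, shift the piles from the $i$-th particle onwards one step to the left, starting with the leftmost. This takes at most $k$ moves of $\mathcal D_L$. None of them increases $m$, so $\mu$ decreases by at most a constant factor. Also $\mathcal D_L(\phi f)\le C(\mathcal D_L(f)+\|f\|_2^2)$, because $\phi$ is Lipschitz. Extending $\phi f$ by zero, we obtain
$$\mathcal H_L(\phi f)\le C\big(\mathcal E_L(f)+\|f\|_2^2\big).\tag{26}$$

**Smoothing.** For a single coordinate, $\|F\|_\infty^2\le C\|F\|_2(\|F\|_2+\mathcal H_L(F)^{1/2})$. So its heat kernel is at most $Cs^{-1/2}$ for $s\le1$, and that of the product chain is at most $Cs^{-k/2}$. The spectral theorem then gives $\|F\|_2^2\le s\mathcal H_L(F)+Cs^{-k/2}\|F\|_1^2$. With (26), this yields the Nash inequality
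$$\|f\|_2^2\le Cs\big(\mathcal E_L(f)+\|f\|_2^2\big)+Cs^{-k/2}\|f\|_1^2,\qquad s\le1 .$$
By Nash's argument [8], for each $s>0$ and uniformly in $L$,
$$\|P^L_s\|_{L^2(\mu)\to L^\infty}\le C_s .\tag{27}$$

**Compactness.** By min–max and Arzelà–Ascoli, the eigenvalues and eigenfunctions of a single coordinate converge to those of the form $\int_0^1(F')^2$ on $L^2(\delta_0+dy)$. The limiting eigenfunctions are trigonometric, hence smooth.

Suppose that $\mathcal E_L(f_L)+\|f_L\|_2^2$ is bounded. Expand each $\phi f_L$ in products of eigenfunctions. By (26) the tails are uniformly small in $L^2$, so a subsequence of $f_L$ converges strongly to some $f$. By Fatou's lemma, the expansion of $\phi f$ converges in the norm of the limiting product form. On the chart, this norm is equivalent to $(\mathcal E+\|\cdot\|_2^2)^{1/2}$.

Multiply the partial sums by a Lipschitz cutoff that is supported in the chart and equals one on the support of $\phi$. This gives Lipschitz functions on $\Sigma_k$ converging to $\phi f$ in that norm. Lipschitz functions lie in the domain of $\mathcal E$, since their mollifications on $\mathbb T^k$ converge uniformly with bounded energy. Hence $f$ lies in the domain of $\mathcal E$.

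**Convergence of the forms.** By the Dirichlet principle, the minimum of $\mathcal E_L$ over all extensions of a function $h$ on $S$ is
$$\frac{L^2}2\sum_{\xi,\xi'\in S}\mu(\xi)Q(\xi,\xi')\big(h(\xi')-h(\xi)\big)^2.\tag{28}$$

For the lower bound, let $f_L\to f$ as above. Keep only the free cluster moves in (28), which have rate $\frac12+O(\varepsilon)$. Lower semicontinuity of discrete Dirichlet integrals, on compact sets of configurations of a fixed type, gives $\liminf\mathcal E_L(f_L)\ge\mathcal E(f)$.

For the upper bound, take a symmetric $f\in C^1(\mathbb T^k)$, and let $f_L$ be the harmonic extension of $f|_S$. It is bounded and $\mu(S^c)\to0$, so $f_L\to f$ strongly. The terms of (28) are of three kinds.

* Free moves contribute $\mathcal E(f)+o(1)$.
* Transitions of $Q_{\rm hit}$ change $f$ by $O(1/L)$ and start from a set of measure $O(1/L)$. They contribute $O(1/L)$.
* Excursions with $j+1\ge2$ slow jumps have probability at most $(C\varepsilon)^j$. They visit at most $k+j+1$ sites, so they change $f$ by $O(j/L)$. Together they contribute $O(\varepsilon)$.

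So $\mathcal E_L(f_L)\to\mathcal E(f)$ for $f$ in a core. With the compactness and the lower bound, this proves that $\mathcal E_L\to\mathcal E$ in the sense of Mosco. Mosco convergence implies strong $L^2$ convergence of the semigroups [20].

**Conclusion.** For $f\in C(\Sigma_k)$ and $0<s<t$, (27) gives
$$\|P_t^Lf-P_tf\|_\infty\le C_s\|P^L_{t-s}f-P_{t-s}f\|_{L^2(\mu)}+\|P_{t-s}f-P_tf\|_\infty+\|P^L_sP_tf-P_tf\|_\infty .$$
Let $L\to\infty$ and then $s\to0$. The three terms vanish by Mosco convergence, the Feller property and (25), respectively. This proves (24). ∎
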